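# Escaping a random archipelago: Lundh's problem and Kahane's covering criterion in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when random obstacles leave a way out, for Brownian motion and for straight rays. First, we solve Lundh's percolation diffusion problem for every locally finite Poisson process of compact obstacles in every Greenian domain. The obstacles behave like an explicit deterministic Schrödinger potential, and their mean hitting probability is within a factor 2 of its killing probability. Second, escape along rays is a Dvoretzky covering problem. We prove that Kahane's capacity criterion for covering an arbitrary compact set holds in every dimension for balls, cubes, spherical caps and convex bodies of bounded eccentricity. In particular, covering depends only on their volumes. For homothetic polytopes we also allow an arbitrary distribution of centres.

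## 1. Background and results

### 1.1 Escape by diffusion

A relatively closed subset of a domain is *avoidable* if Brownian motion, started at some point outside it, has positive probability of never hitting it before leaving the domain. Lundh [18] asked when a Poisson collection of balls in the unit ball $\mathbb B\subset\mathbb R^d$ is avoidable. He answered this for radial intensities and constant hyperbolic radius.

The best previous result I know is that of Carroll, O'Donovan and Ortega-Cerdà [6]. Let $d\ge3$, and take closed balls $\overline B(x,\phi(x))$ whose centres have Poisson intensity $\nu(x)\,dx$. Assume:

* **(H1)** $\phi$ and $\nu$ vary by at most a fixed factor on each $B(x,(1-|x|)/2)$, and $0<\phi(x)\le c_0(1-|x|)$ with $c_0<1$.
* **(H2)** $(1-|x|)^2\phi(x)^{d-2}\nu(x)$ is bounded.

They prove that the union is avoidable if and only if
$$\int_{\mathbb B}\frac{(1-|x|^2)^2}{|x-\tau|^d}\,\phi(x)^{d-2}\nu(x)\,dx<\infty\tag{1}$$
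for a set of $\tau\in\partial\mathbb B$ of positive measure. Mimica and Vondraček [20] prove an analogue for Lévy processes in $\mathbb R^d$, also for balls and under regularity hypotheses. For single-site traps of a Markov chain, Pemantle and Volkov [21] compare fixed traps with traps resampled at each step.

We remove all assumptions on shape, size and regularity. Let $D\subset\mathbb R^d$, $d\ge2$, be a Greenian domain. Let $X$ be Brownian motion killed on leaving $D$, with laws $\mathbf P_x$, lifetime $\zeta$ and Green function $G$. For compact $K\subset D$, let $T_K=\inf\{t\in(0,\zeta):X_t\in K\}$, with $\inf\emptyset=\infty$. Let $e_K$ be the equilibrium measure of $K$, so that $Ge_K(x)=\mathbf P_x(T_K<\infty)$.

Let $\Pi$ be a point process of nonempty compact subsets of $D$, independent of $X$. Assume its mean measure $\Lambda$ is locally finite: $\Lambda\{K:K\cap C\ne\emptyset\}<\infty$ for each compact $C\subset D$. The *archipelago* $\mathcal A$ is the union of the sets of $\Pi$. Put
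$$V=\int e_K\,\Lambda(dK),\qquad N=\Lambda\{K:T_K<\infty\}.$$
Let $A$ be the total additive functional of $V$. If $V$ has a density, then $A=\int_0^\zeta V(X_t)\,dt$.

**Theorem 1.**

1. For every $x\in D$, the events $\{N<\infty\}$ and $\{A<\infty\}$ coincide $\mathbf P_x$-a.s.
2. If $\Pi$ is Poisson and $p(x)$ is the probability, averaged over $\Pi$, that $X$ hits $\mathcal A$ from $x$, then
$$\tfrac12\,p(x)\le 1-\mathbf E_xe^{-A}\le 2\,p(x).$$
3. Suppose $\operatorname{Var}\Pi(\mathcal B)\le C\Lambda(\mathcal B)$ whenever $\Lambda(\mathcal B)<\infty$. If $\frac12\Delta u=uV$ has a nonzero bounded subharmonic solution $u\ge0$ in $D$, then $\mathcal A$ is a.s. avoidable. Otherwise it is a.s. unavoidable.

The variance hypothesis holds for all Poisson processes and all independent families of obstacles, including deterministic ones.

In the ball the criterion becomes explicit. Partition $\mathbb B$ into Whitney cubes $Q$ of side $\ell(Q)$, and put
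$$\gamma(Q)=\sup\{\sigma(Q):0\le\sigma\le 1_QV,\ G\sigma\le1\},\qquad W(\tau)=\sum_{Q\cap[0,\tau)\ne\emptyset}\frac{\gamma(Q)}{\ell(Q)^{d-2}}.$$

**Theorem 2.** Let $D=\mathbb B$ and assume the variance hypothesis.

1. $\mathcal A$ is a.s. avoidable if and only if $W<\infty$ on a subset of $\partial\mathbb B$ of positive measure.
2. For balls satisfying (H1) alone, this holds if and only if
$$\int_0^1(1-t)\,\chi(t\tau)\,\nu(t\tau)\,dt<\infty\tag{2}$$
for a set of $\tau$ of positive measure. Here $\chi=\phi^{d-2}$ if $d\ge3$, and $\chi(x)=1/\log\frac{1-|x|}{\phi(x)}$ if $d=2$.
3. If $\Lambda$ is rotation invariant, with obstacles of any shape, it holds if and only if $\int\mathbf P_0(T_K<\infty)\,\Lambda(dK)<\infty$.

Criterion (1) is false without (H2). Take $\phi(x)=(1-|x|)/2$ and $\nu(x)=|x-\tau_0|^{-3d}$, where $|\tau_0|=1$. Then (1) fails for every $\tau$, while (2) holds for every $\tau\ne\tau_0$.

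### 1.2 Escape along rays, and random covering

A ray from the origin escapes exactly when its direction is not covered by the shadows of the obstacles. This is Dvoretzky's covering problem on a sphere. The following is known.

* Shepp [23] characterized covering of the whole circle.
* Kahane [16] gave a capacity criterion for compact subsets of the circle. In higher dimensions he treated homothetic simplices, and left balls and cubes open.
* Zhou [24] recently characterized covering of the *whole torus* by *Euclidean balls*.
* Anttila and Myllyoja [1] recently treated arbitrary distributions of centres on the *line*.

For a kernel $k\ge0$, put $I_k(\sigma)=\iint k\,d\sigma\,d\sigma$. Let $\operatorname{Cap}_k(F)=\sup 1/I_k(\sigma)$, the supremum being over probability measures carried by $F$. A function $\kappa(t)$ stands for the kernel $\kappa(\operatorname{dist}(x,y))$.

Let $F$ be a compact subset of an $n$-dimensional Riemannian manifold. Call a random open set $O$ *$M$-regular of size $v\in(0,2^{-n}]$* if, for every nonempty compact $S\subset F$,
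$$v\Big(1-\frac{M\operatorname{diam}S}{v^{1/n}}\Big)_+\le\mathbb P(S\subset O)\le v\Big(1-\frac{\operatorname{diam}S}{Mv^{1/n}}\Big)_+.\tag{3}$$
We check in §5 that the following are regular, with $v$ the normalized volume:

* uniformly placed caps on the sphere $\mathbb S^n$;
* uniform translates in $\mathbb T^n$ of open convex sets of diameter at most $1/4$ with bounded ratio of diameter to inradius.

For a σ-finite measure $\beta$ on $(0,2^{-n}]$, put
$$\kappa(t)=\exp\int v\,(1-t/v^{1/n})_+\,\beta(dv).$$

**Theorem 3.**

1. Let $O_j$ be independent and $M$-regular, of sizes $v_j\to0$, and let $\beta=\sum_j\delta_{v_j}$. Then $\mathbb P(F\subset\limsup O_j)$ is $1$ if $\operatorname{Cap}_\kappa(F)=0$, and is $0$ otherwise.
2. Let the sizes instead form a Poisson process of intensity $\beta$, the sets being conditionally independent and $M$-regular. Then, with $C=C(M,F)$,
$$C^{-1}\operatorname{Cap}_\kappa(F)\le\mathbb P(F\text{ is not covered})\le C\operatorname{Cap}_\kappa(F).$$
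3. If $F$ has positive volume, then $\operatorname{Cap}_\kappa(F)=0$ if and only if $\int_0^1t^{n-1}\kappa(t)\,dt=\infty$.

Shapes and orientations may change with $j$, and they do not enter the criterion. For example, if $v_j=c/j$ for large $j$, then $F$ is covered infinitely often exactly when its capacity for the Riesz kernel $t^{-cn}$ vanishes. Zhou's theorem is the case of balls with $F=\mathbb T^n$.

The next theorem extends the criterion of [1] to every dimension, for cubes and all other convex polytopes.

**Theorem 4.** Let $P\subset\mathbb R^n$ be a bounded open convex polytope containing $0$. Let $Z_j$ be i.i.d. with an arbitrary law $\mu$, let $r_j\downarrow0$, and put $O_j=Z_j+r_jP$. For compact $F\subset\mathbb R^n$ define
$$v_j(x)=\mathbb P(x\in O_j),\quad k(x,y)=\exp\sum_j\mathbb P(x,y\in O_j),\quad F_*=\Big\{x\in F:\sum_jv_j(x)^2<\infty\Big\}.\tag{4}$$
Then $F\subset\limsup O_j$ a.s. if and only if $\operatorname{Cap}_k(F_*)=0$.

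Finally we return to Lundh's model. For homogeneous obstacles in the hyperbolic plane, visibility was studied in [4].

**Corollary 5.** Take any locally finite rotation-invariant Poisson process of closed balls in $\mathbb B$, and put $n=d-1$. Let $\beta$ be the intensity of the normalized areas of their shadows, restricted to $(0,2^{-n}]$. Let $F\subset\partial\mathbb B$ be compact. With positive probability some radius ending in $F$ misses the interiors of all obstacles if and only if $\operatorname{Cap}_\kappa(F)>0$.

We do not treat covering by arbitrarily oriented convex bodies of unbounded eccentricity, or by Euclidean balls with arbitrary $\mu$.

**Sources of ideas.** Replacing many small holes by a potential is classical in homogenization [7, 15]. Theorem 1 involves no limit and no smallness. Its proof combines an exponential law going back to Azéma [3] with an argument in the spirit of Jeulin's lemma [14]. Proposition 7 uses Cairoli's maximal inequality [5] as it is used in multiparameter potential theory [17]; see also [8]. Comparisons of covering probabilities on the circle appear in [13], and Poissonization goes back to Mandelbrot [19].

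## 2. Proof of Theorem 1

### Preliminaries

We use standard facts from [22] and [9, §5.1]. Call a measure $\sigma$ *admissible* if $G(1_C\sigma)$ is bounded for every compact $C\subset D$. It then has a continuous additive functional $A^\sigma_t$, finite for $t<\zeta$ and additive in $\sigma$, with
$$\mathbf E_x\int_0^\zeta f(X_t)\,dA_t^\sigma=G(f\sigma)(x)\qquad(f\ge0,\ x\in D).$$
Write $A^\sigma=A^\sigma_\zeta$ and $G_\sigma f=G(f\sigma)$. Kac's moment formulas are
$$\mathbf E_x(A^\sigma)^j=j!\,G_\sigma^j1(x),\qquad \mathbf E_x[A^\sigma A^{\sigma'}]=G_\sigma G_{\sigma'}1(x)+G_{\sigma'}G_\sigma1(x).\tag{5}$$

Put $H_\sigma(x)=\mathbf P_x(A^\sigma<\infty)$ and $w_\sigma(x)=\mathbf E_xe^{-A^\sigma}$. The function $H_\sigma$ is harmonic, because its defining event is shift invariant. By the Markov property,
$$G(w_\sigma\sigma)(x)=\mathbf E_x\int_0^\zeta e^{-(A^\sigma-A^\sigma_t)}dA^\sigma_t=\mathbf E_x[1-e^{-A^\sigma};A^\sigma<\infty].$$
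Thus
$$w_\sigma+G(w_\sigma\sigma)=H_\sigma.\tag{6}$$

The measure $V$ is admissible, since $G(1_CV)\le\Lambda\{K:K\cap C\neq\emptyset\}$. Fix $x$ and write $A^K=A^{e_K}$. By (5), $K\mapsto A^K$ is a Borel map into $L^2(\mathbf P_x)$, so it has a jointly measurable version. Moreover,
$$A=\int A^K\,\Lambda(dK)\quad\text{a.s.}\tag{7}$$
Indeed, for finite $\Lambda$ the bilinear formula in (5) shows that the difference has second moment zero. A general $\Lambda$ is a countable sum of finite measures.

### The key identity

*Given $\mathcal F_{T_K}$, on $\{T_K<\infty\}$, the variable $A^K$ is exponential with mean one.*

To see this, note that the functional does not grow before $T_K$, and that $X_{T_K}$ is a.s. a regular point of $K$. We have $Ge_K=1$ at regular points, hence $e_K$-a.e. By (5), the $j$-th moment of $A^K$ from a regular point is $j!$. These moments determine the exponential law, and the strong Markov property finishes the argument.

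Now rank the obstacles in the order in which the path meets them. For $T_K<\infty$ and $s\in[0,1]$, put
$$R(K,s)=\Lambda\{L:T_L<T_K\}+s\,\Lambda\{L:T_L=T_K\}.$$
This is finite by local finiteness, and it is $\mathcal F_{T_K}$-measurable. For a fixed path, let $m$ be the restriction of $\Lambda\otimes ds$ to $\{K:T_K<\infty\}\times[0,1]$. Then $R$ is the randomized distribution-function transform of $T_K$, so it maps $m$ to Lebesgue measure on $[0,N)$. Fubini's theorem and conditioning at each $T_K$ give, for Borel $f\ge0$,
$$\mathbf E_x\int f(R,A^K)\,dm=\mathbf E_x\int_0^N\!\!\int_0^\infty f(r,a)e^{-a}\,da\,dr.\tag{8}$$

### Parts 1 and 2

Take $f(r,a)=ae^{-r}$. Since $R\le N$, (7) and (8) give
$$\mathbf E_x[Ae^{-N};N<\infty]\le\mathbf E_x[1-e^{-N}].\tag{9}$$
In particular, $A<\infty$ a.s. on $\{N<\infty\}$.

Next take $f(r,a)=\lambda^{-1}1_{\{r<\lambda\}}(1-e^{-\varepsilon\lambda a})$, with $\lambda,\varepsilon>0$. The measure $\lambda^{-1}1_{\{R<\lambda\}}m$ has mass at most one. Jensen's inequality therefore gives $\int f(R,A^K)\,dm\le1-e^{-\varepsilon A}$. By (8),
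$$\mathbf E_x[1-e^{-\varepsilon A}]\ge\frac{\varepsilon}{1+\varepsilon\lambda}\,\mathbf E_x[N\wedge\lambda].\tag{10}$$
Letting $\lambda\to\infty$ and then $\varepsilon\to0$ gives $\mathbf P_x(A=\infty)\ge\mathbf P_x(N=\infty)$. This proves part 1.

For Poisson obstacles, $p(x)=\mathbf E_x[1-e^{-N}]$. The lower bound in part 2 follows from (10) with $\lambda=\varepsilon=1$. The upper bound follows from (9) and
$$1-e^{-A}\le(1-e^{-N})+Ae^{-N}1_{\{N<\infty\}}.$$

### Part 3

Write $H=H_V$ and $w=w_V$. Either $H>0$ everywhere or $H\equiv0$. We first recall the standard link with the Liouville property (compare [11]). If $H>0$, then $w$ is a nonzero solution by (6). Conversely, if $u$ is a solution as in the theorem, then $u(X_t)e^{-A^V_t}$ is a bounded local martingale on $[0,\zeta)$. Stopping along an exhaustion of $D$ gives $u\le\|u\|_\infty w$. So a nonzero solution exists exactly when $H>0$.

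Given the path, the number of obstacles it meets has mean $N$. This number is a.s. finite if $N<\infty$. It is a.s. infinite if $N=\infty$, by Chebyshev's inequality applied to subfamilies of large finite mean. Part 1 and Fubini's theorem show that, for each $x$ and almost every $\Pi$,
$$\mathbf P_x(X\text{ meets only finitely many obstacles})=H(x).$$

Suppose $H>0$. The path eventually leaves every compact subset of $D$. So, for almost every $\Pi$, there is a rational $t$ such that with positive probability $t<\zeta$ and $X$ misses $\mathcal A$ during $[t,\zeta)$. By the Markov property, $\mathcal A$ is avoidable.

Suppose $H\equiv0$. For almost every $\Pi$, the probability of avoiding $\mathcal A$ vanishes at almost every starting point. It is harmonic on $D\setminus\mathcal A$, so it vanishes there identically. ∎

## 3. Proof of Theorem 2

We use Fatou's theorem and Littlewood's theorem, which says that a Green potential in $\mathbb B$ has radial limit $0$ a.e. [2, §4.6]. For related Wiener tests for deterministic balls, see [10].

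We ignore finitely many cubes near the origin, so that $G(0,\cdot)\asymp\ell(Q)$ on $Q$. Define $W_\rho$ like $W$, but sum over all cubes within hyperbolic distance $\rho$ of the radius. We prove that, for every $\rho>0$,
$$|\{W<\infty\}|>0\ \Longrightarrow\ H>0\ \Longrightarrow\ |\{W_\rho<\infty\}|>0.\tag{11}$$
Since $W\le W_\rho$, this gives part 1.

**First implication.** Let $W$ be bounded on a set $E$ of positive measure, and let $\omega(y)$ be the harmonic measure of $E$ from $y$. Let $\mathcal Q$ be the family of cubes meeting $\{\omega>1-\delta\}$.

The shadow $S_Q=\{\tau:Q\cap[0,\tau)\ne\emptyset\}$ has measure at least $c\ell(Q)^{d-1}$. The Poisson kernel is at least $c\ell(Q)^{1-d}$ on $Q\times S_Q$. Hence $|S_Q\setminus E|\le C\delta\ell(Q)^{d-1}$ for $Q\in\mathcal Q$. For small fixed $\delta$, it follows that
$$\sum_{Q\in\mathcal Q}\ell(Q)\gamma(Q)\le C\int_EW<\infty.$$

Put $V_Q=1_QV$. Its potential is bounded, so $H_{V_Q}=1$. By (6), the measure $w_{V_Q}V_Q$ has potential $1-w_{V_Q}\le1$. Its mass is therefore at most $\gamma(Q)$, and
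$$\mathbf E_0[1-e^{-A^{V_Q}}]=G(w_{V_Q}V_Q)(0)\le C\ell(Q)\gamma(Q).$$
Thus $\sum_{Q\in\mathcal Q}A^{V_Q}<\infty$ a.s. With probability $\omega(0)>0$ we have $\omega(X_t)\to1$, and then the path eventually stays in the union of $\mathcal Q$. Hence $H(0)>0$.

**Second implication.** Choose $\eta>0$ and a set $E$ of positive measure on which the radial limit of $H$ exceeds $\eta$. Choose $\sigma_Q\le V_Q$ with $G\sigma_Q\le1$ and mass at least $\gamma(Q)/2$. Put $\sigma=\varepsilon\sum_Q\sigma_Q$, where $0<\varepsilon\le1$.

Since $H_\sigma\ge H$, (6) and Littlewood's theorem show that, for a.e. $\tau\in E$, we have $w_\sigma(t\tau)>\eta$ for all $t$ near $1$.

Suppose $w_\sigma(y)>\eta$. Let $U$ be a hyperbolic ball about $y$ of sufficiently large radius, depending only on $\rho$ and $d$. It meets boundedly many cubes, so $G(1_U\sigma)\le C_\rho\varepsilon$. By (6), $w_\sigma+G(1_Uw_\sigma\sigma)$ is nonnegative and harmonic in $U$. Harnack's inequality gives
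$$w_\sigma\ge c_\rho\eta-C_\rho\varepsilon$$
on every cube within hyperbolic distance $\rho$ of $y$. Fix $\varepsilon$ so that the right side is positive.

Finally, summing over the cubes in $W_\rho(\tau)$, we have
$$\int_{\partial\mathbb B}\sum_Q\ell(Q)^{2-d}\int_Qw_\sigma\,d\sigma\,d\tau\le C\sum_{\text{all }Q}\ell(Q)\int_Qw_\sigma\,d\sigma\le C\,G(w_\sigma\sigma)(0)\le C.$$
For a.e. $\tau\in E$, the sum on the left is thus finite, and $w_\sigma$ is bounded below on all but finitely many of its cubes. Hence $W_\rho(\tau)<\infty$. This proves (11).

**Part 2.** Put $K_x=\overline B(x,\phi(x))$. On $\partial K_x$ we have $G(x,\cdot)\asymp1/\chi(x)$. Since $Ge_{K_x}(x)=1$, the mass of $e_{K_x}$ is comparable to $\chi(x)$. The maximum principle gives $Ge_{K_x}\le C\chi(x)G(x,\cdot)$.

By (H1), the function $(1-|x|)^2\chi(x)\nu(x)$ varies by a bounded factor over bounded hyperbolic distances. Let $m_Q$ be its value at the centre of $Q$. The measure $V^Q=\int_Qe_{K_x}\nu(x)\,dx$ has three properties:

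* its mass is comparable to $m_Q\ell(Q)^{d-2}$;
* it is carried by cubes at bounded hyperbolic distance from $Q$;
* its potential is at most $Cm_Q$, because $\sup_y\int_QG(x,y)\,dx\le C\ell(Q)^2$.

The first two give $\gamma(Q)\le V(Q)\le Cm_Q\ell(Q)^{d-2}$. For a lower bound, test the definition of $\gamma$ on the cubes near $Q$ with the restrictions of $V^Q/(1+Cm_Q)$. For a suitable $\rho$, we obtain
$$W(\tau)\le C\sum_{Q\cap[0,\tau)\ne\emptyset}m_Q,\qquad \sum_{Q\cap[0,\tau)\ne\emptyset}\min(1,m_Q)\le CW_\rho(\tau).$$
Each of these two sums converges exactly when (2) holds. Now apply (11).

**Part 3.** The stated integral is $GV(0)=\mathbf E_0A$, so its finiteness gives $H>0$. Conversely, suppose $H>0$. Being radial and harmonic, $H$ is constant. The function $w$ is also radial, so (6) and Littlewood's theorem give $w\ge H/2$ outside a compact set $C$. By (6) again, $GV(0)\le G(1_CV)(0)+2<\infty$. ∎

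## 4. Covering: three tools and the proof of Theorem 4

In the next three statements, $F$ is any compact metric space. A random open set means the complement of a random compact set.

**Lemma 6 (comparison).** Let $(O_j)$ and $(O_j')$ each be a sequence of independent random open subsets of $F$. Suppose $\mathbb P(S\subset O_j)\ge\mathbb P(S\subset O'_j)$ for all $j$ and all nonempty compact $S\subset F$. Then
$$\mathbb P\Big(F\subset\bigcup O_j\Big)\ge\mathbb P\Big(F\subset\bigcup O_j'\Big).$$

*Proof.* By compactness it suffices to treat finite sequences. Take the two sequences independent, and replace $O'_j$ by $O_j$ one index at a time. Condition on all the other sets, and let $S$ be the compact set they leave uncovered. The conditional covering probability changes from $\mathbb P(S\subset O_j')$ to $\mathbb P(S\subset O_j)$, so it does not decrease. ∎

The lemma reduces the problem to one convenient shape. The next result handles polyhedral shapes, with no invariance assumption.

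**Proposition 7.** Let $f_1,\dots,f_m:F\to\mathbb R$ be continuous. For $b\in\mathbb R^m$ put $P_b=\{x:f_i(x)<b_i\text{ for all }i\}$. Let $b$ range over a Poisson process whose intensity $\Lambda$ is a countable sum of finite measures. Put $k(x,y)=\exp\Lambda\{b:x,y\in P_b\}$. Then
$$\operatorname{Cap}_k(F)\le\mathbb P(F\text{ is not covered})\le9^m\operatorname{Cap}_k(F).$$
The lower bound holds for Poisson processes of arbitrary open sets.

*Proof.* Let $U$ be the uncovered set, $p=\mathbb P(U\ne\emptyset)$ and $C_x=\{b:x\in P_b\}$. If $\Lambda$ is finite and $\sigma$ is a finite measure on $F$, put
$$Y=\int1_{\{y\in U\}}e^{\Lambda(C_y)}\,\sigma(dy).$$
Then $\mathbb EY=\sigma(F)$ and $\mathbb EY^2=I_k(\sigma)$. Cauchy–Schwarz gives the lower bound. It extends to infinite $\Lambda$ by increasing approximation and compactness.

For the upper bound we may assume $p>0$.

*Step 1: $F$ and $\Lambda$ finite.* On $\{U\neq\emptyset\}$, choose a point $\xi\in U$ by a fixed rule. Define $Y$ using $\sigma(x)=\mathbb P(U\ne\emptyset,\ \xi=x)$. This measure has mass $p$.

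For Borel $R\subset\mathbb R^m$, let $E_R$ be conditional expectation given the Poisson points in $R$. Independence on disjoint sets gives $E_RE_{R'}=E_{R\cap R'}$. For $J\subset\{1,\dots,m\}$ put
$$R(x,J)=\{b:b_i>f_i(x)\text{ for all }i\in J\},\qquad Y_J=\max_{x\in F}E_{R(x,J)}Y.$$
For fixed $i$ the sets $R(x,\{i\})$ are nested. By Doob's inequality, the operator $M_i:Z\mapsto\max_xE_{R(x,\{i\})}|Z|$ has $L^2$ norm at most $2$. Since $E_{R(x,J)}=\prod_{i\in J}E_{R(x,\{i\})}$, we have $Y_J\le(\prod_{i\in J}M_i)Y$. Hence
$$\|Y_J\|_2\le2^{|J|}\|Y\|_2.\tag{12}$$

Given $x,y\in F$, take $J=\{i:f_i(y)\le f_i(x)\}$. Then
$$C_y\cap R(x,J)=C_y\cap C_x.$$
Indeed, $C_x\subset R(x,J)$, while for $b\in C_y$ and $i\notin J$ we have $b_i>f_i(y)>f_i(x)$. On the event $\{x\in U\}$, the set $C_y\cap C_x$ contains no Poisson point. So on that event
$$E_{R(x,J)}\big[1_{\{y\in U\}}e^{\Lambda(C_y)}\big]=e^{\Lambda(C_y)-\Lambda(C_y\setminus C_x)}=k(x,y).$$
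Group the points $y$ according to $J$. This gives $\sum_yk(x,y)\sigma(y)\le\sum_JY_J$ for every $x\in U$. Put $x=\xi$, take expectations, and use Cauchy–Schwarz and (12):
$$I_k(\sigma)\le\mathbb E\Big[\sum_JY_J;\,U\ne\emptyset\Big]\le3^m\sqrt{p\,I_k(\sigma)}.$$
Thus the probability measure $\sigma/p$ has energy at most $9^m/p$.

*Step 2: the general case.* Write $\Lambda=\sum_l\Lambda_l$ with each $\Lambda_l$ finite. At stage $j$, keep only the points from $\Lambda_1,\dots,\Lambda_j$ that lie in $[-j,j]^m$, and round their coordinates down to $2^{-j}\mathbb Z$. The resulting obstacles increase to the original ones. Their kernels $k_j$ are lower semicontinuous and increase to $k$.

At stage $j$ only finitely many different obstacles can occur. So $F$ may be replaced by a finite set containing one point from each atom of the algebra they generate. The noncovering probability is at least $p$. Step 1 gives a probability measure $\sigma_j$ on $F$ with $I_{k_j}(\sigma_j)\le9^m/p$.

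A subsequential weak limit $\sigma$ satisfies $I_{k_l}(\sigma)\le9^m/p$ for every $l$, by lower semicontinuity. Monotone convergence gives $I_k(\sigma)\le9^m/p$. ∎

The third tool is the classical second-moment argument of Billard and Kahane; see [1].

**Lemma 8.** Let $O_j$ be independent random open sets, and use the notation (4). If $\operatorname{Cap}_k(F_*)>0$, then $\mathbb P(F\subset\limsup O_j)=0$.

*Proof.* By restricting and normalizing a measure of finite energy, we find $j_0$ and a probability measure $\sigma$ of finite energy carried by $\{x:\sum_{j\ge j_0}v_j(x)^2\le1/4\}$. Put
$$Y_l=\int\prod_{j=j_0}^l\frac{1_{\{x\notin O_j\}}}{1-v_j(x)}\,\sigma(dx).$$
If $v,v'\le1/2$ and $0\le u\le\min(v,v')$, then
$$\frac{1-v-v'+u}{(1-v)(1-v')}\le1+u(1+2v)(1+2v')\le e^{u+4v^2+4v'^2}.$$
Hence $\mathbb EY_l=1$ and $\mathbb EY_l^2\le e^2I_k(\sigma)$. By Cauchy–Schwarz and compactness, $\bigcup_{j\ge j_0}O_j$ fails to cover $F$ with positive probability. Kolmogorov's zero–one law completes the proof. ∎

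**Proof of Theorem 4.** Necessity is Lemma 8. Suppose $\operatorname{Cap}_k(F_*)=0$, and put
$$F_i=\{x\in F:v_j(x)\le j^{-3/4}\text{ for all }j\ge i\}.$$
Each $v_j$ is lower semicontinuous, so $F_i$ is compact. Also $F_i\subset F_*$.

*Points outside $\bigcup_i F_i$.* We use the ε-net theorem [12]. For a class of finite VC dimension, the probability that $l$ i.i.d. samples miss some member of mass greater than $\varepsilon$ is at most $Cl^Ce^{-c\varepsilon l}$.

The sets $x-rP$ form such a class, being intersections of a fixed number of half-spaces. Use the samples $Z_l$ with $j/2<l\le j$, and take $\varepsilon=j^{-3/4}$. By Borel–Cantelli, a.s. for all large $j$, every $x$ with $v_j(x)>j^{-3/4}$ lies in $Z_l+r_jP\subset O_l$ for some $l\in(j/2,j]$. So all points of $F\setminus\bigcup_iF_i$ are covered infinitely often.

*Points of $F_i$.* Fix $i$ and an integer $h\ge0$. Let $\Gamma_1<\Gamma_2<\cdots$ be the arrival times of an independent unit-rate Poisson process. For an integer $q\ge1$ put $\theta(s)=\lceil s+s^{2/3}\rceil+q$. The sets
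$$O_l'=Z_{l+h}+r_{\theta(\Gamma_l)}P$$
form a Poisson process of the type in Proposition 7. Its kernel is
$$k'(x,y)=\exp\sum_j\lambda_j\,\mathbb P(x,y\in O_j),\qquad\lambda_j=|\theta^{-1}(j)|\ge1-C_qj^{-1/3}.$$
Since $\sum_j j^{-1/3-3/4}<\infty$, we have $k'\ge ck$ on $F_i\times F_i$. Hence $\operatorname{Cap}_{k'}(F_i)=0$, and the sets $O'_l$ cover $F_i$ a.s.

Almost surely $\Gamma_l=l+o(l^{2/3})$. So the event that $\theta(\Gamma_l)\ge l+h$ for all $l$ has probability tending to $1$ as $q\to\infty$. On this event $O_l'\subset O_{l+h}$ for all $l$. Therefore $F_i\subset\bigcup_{j>h}O_j$ a.s., for every $i$ and $h$. ∎

## 5. Proofs of Theorem 3 and Corollary 5

**Lemma 9.** Let $F$ be as in Theorem 3, let $\kappa\ge0$ be nonincreasing, and let $L>0$. Then $\operatorname{Cap}_{\kappa(L\,\cdot)}(F)\asymp\operatorname{Cap}_\kappa(F)$, with constants depending only on $L$ and $F$. Moreover, every probability measure $\sigma$ on $F$ satisfies
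$$D_\sigma(t):=(\sigma\otimes\sigma)\{\operatorname{dist}<t\}\ge ct^n\qquad(0<t\le1).\tag{13}$$

*Proof.* By symmetry, assume $L\ge1$. Using a maximal $t/2$-separated set, partition $F$ into Borel cells $B_i$, each lying in the open ball of radius $t/2$ about its own net point. Then $D_\sigma(t)\ge\sum_i\sigma(B_i)^2$. For $t\le1$ there are at most $Ct^{-n}$ cells, which gives (13).

Each cell is within distance $Lt$ of boundedly many others. Hence
$$D_\sigma(Lt)\le C\sum_i\sigma(B_i)^2\le CD_\sigma(t).$$
Taking limits gives the same comparison with non-strict inequalities in the definition of $D_\sigma$. Integrating over the level sets of $\kappa$ shows that the two energies of $\sigma$ are comparable. ∎

**Proof of Theorem 3.**

*Part 3.* Normalized volume on $F$ satisfies $D_\sigma(t)\le Ct^n$. Combine this with (13), and integrate over the level sets of $\kappa$.

*Noncovering.* By (3) with $S=\{x,y\}$, the kernel $k$ of either model is at most $\kappa(\operatorname{dist}(x,y)/M)$. Proposition 7 and Lemma 9 give the lower bound in part 2.

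In part 1, reorder so that $v_j$ is nonincreasing. Suppose $\operatorname{Cap}_\kappa(F)>0$. By (13), $\kappa(t)\le Ct^{-n}$ for $t\le1$. Taking $t=v_j^{1/n}/2$ gives $jv_j/2\le C+\log(1/v_j)$. Hence $v_j=O(j^{-1}\log j)$, and so $F_*=F$. Lemmas 8 and 9 give $\mathbb P(F\subset\limsup O_j)=0$.

*Covering.* Using dilated coordinate charts, write $F$ as a finite union of small compact pieces $F'$, each with a map $\psi:F'\to[1/4,3/4]^n$ such that
$$M\operatorname{dist}(x,y)\le|\psi(x)-\psi(y)|_\infty\le L\operatorname{dist}(x,y).$$
The number of pieces and $L$ depend only on $M$ and $F$.

For each size $v$, put $a=v^{1/n}\le1/2$. Let $Q_v$ be the open axis-parallel cube of side $a$ with centre uniform in $[0,1]^n$. Let $S\subset F'$ be nonempty and compact, let $s_i$ be the coordinate widths of $\psi(S)$, and put $s=\max_is_i$. Then
$$v(1-ns/a)_+\le\mathbb P(\psi(S)\subset Q_v)=\prod_i(a-s_i)_+\le v(1-s/a)_+.\tag{14}$$

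Since $s\ge M\operatorname{diam}S$, (3) and the upper bound in (14) give
$$\mathbb P(S\subset\psi^{-1}(Q_v))\le\mathbb P(S\subset O)$$
for every $M$-regular $O$ of size $v$. By Lemma 6, the original sets are at least as likely to cover $F'$ as independent cubes of the same sizes are to cover $\psi(F')$. In part 2 we apply the lemma conditionally on the sizes.

By the lower bound in (14), the kernel $k^\square$ of the cubes satisfies $k^\square(\psi(x),\psi(y))\ge\kappa(nL\operatorname{dist}(x,y))$. Lemma 9 gives
$$\operatorname{Cap}_{k^\square}(\psi(F'))\le C\operatorname{Cap}_\kappa(F).$$

For part 2, apply Proposition 7 with $m=2n$ and sum over the pieces. For part 1, suppose $\operatorname{Cap}_\kappa(F)=0$. By Theorem 4, every tail of the sequence of cubes covers $\psi(F')$ a.s. By the comparison, every tail of $(O_j)$ covers $F'$ a.s. ∎

**Verification of (3).** Put $t=\operatorname{diam}S$.

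Let $g$ be open and convex, with volume $v$, inradius $r$ and diameter $R\le1/4$. The set of points of $g$ at distance greater than $t$ from $\partial g$ contains a translate of $(1-t/r)g$ when $t<r$. So a uniform translate of $g$ contains $S$ with probability at least $v(1-nt/r)_+$.

For the upper bound, the function $\delta(z)=|g\setminus(g+z)|$ on $\mathbb R^n$ is subadditive and equals $v$ for $|z|\ge R$. Hence $\delta(z)\ge v\min(1,|z|/(2R))$. Apply this to two points of $S$ at distance $t$: the probability is at most $v(1-t/(2R))_+$. If $R/r$ is bounded, then $r\asymp R\asymp v^{1/n}$, and (3) follows.

Now take a cap of angular radius $r\le\pi/2$ and normalized area $v=v(r)\asymp r^n$. For $t<r$, it contains $S$ with probability at least $v(r-t)\ge(1-Ct/r)\,v$. The normalized area of $B(x,r)\setminus B(y,r)$ is a nondecreasing subadditive function of $\operatorname{dist}(x,y)$, equal to $v$ at distance $2r$. As above, the probability is at most $v\,(1-t/(4r))_+$. This proves (3) for caps.

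**Proof of Corollary 5.** An obstacle $\overline B(x,r)$ not containing the origin casts as shadow the open cap of radius $\arcsin(r/|x|)$ about $x/|x|$. Obstacles that contain the origin, or whose shadows have area greater than $2^{-n}$, have centres in a fixed compact subset of $\mathbb B$. Their total intensity is therefore finite, and with positive probability there are none, independently of the other obstacles.

By rotation invariance, the remaining shadows are uniformly placed caps whose sizes form a Poisson process of intensity $\beta$. Apply Theorem 3(2). ∎
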